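\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\sph}{\mathbf S}
\newcommand{\HP}{\mathbf{HP}}
\newcommand{\g}{\mathfrak g}
\newcommand{\mf}{\mathfrak}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Res}{Res}

\title{Gaudin metrics and almost positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every compact Lie group $G$ and every $N$ we construct a left-invariant metric of non-negative curvature on $G^N$ in which a plane has zero curvature exactly when two Lax matrices commute. We use it to find almost positive curvature on $(\sph^{4n-1}\times\sph^{4n-1}\times\sph^{4n-1})/\Sp(1)$ for all $n\ge2$. We also show that any product of $N$ spheres of dimensions $2$ and $3$ has a metric with $\Ric_N>0$. For left-invariant metrics on $(\sph^3)^N$ this is optimal.
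\end{abstract}

How far can a metric of non-negative curvature be pushed towards positive curvature? For some products of two spheres the answer has recently turned out to be all the way. Positive curvature has been announced on $\sph^2\times\sph^2$ by Brendle and Hung \cite{BH}, on $\sph^2\times\sph^3$ and $\sph^3\times\sph^3$ by Guo, Fang and Lu \cite{GFL1,GFL2}, and on $\sph^7\times\sph^7$ by Li and Petersen \cite{LP}. Each of these constructions begins by coupling the two factors with a Cheeger deformation \cite{Ch}, which leaves few planes of zero curvature.

With three or more factors this first step breaks down. A diagonal Cheeger deformation sees only the total momentum of the factors which it couples. Two factors can cancel each other's momentum, and a vector in which they do so spans planes of zero curvature with every vector tangent to the remaining factors. In this paper we introduce a way of coupling any number of factors which does not have this defect.

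A metric has \emph{almost positive curvature} if it is non-negatively curved and all $2$--planes at the points of an open dense set have positive curvature. Examples are due to Petersen and Wilhelm \cite{PW}, Wilking \cite{Wi}, Eschenburg and Kerin \cite{EK}, and DeVito and West \cite{DW}, among others. Closest to ours are Kerin's quotients of $\sph^7\times\sph^7$ by $\sph^1$ and $\sph^3$ \cite{Ke}.

\begin{main}\label{A}
Let $n\ge2$, let $\Sp(1)$ act on $\sph^{4n-1}\subset\HH^n$ by scalar multiplication, and put
\[
M^{12n-6}=(\sph^{4n-1}\times\sph^{4n-1}\times\sph^{4n-1})/\Sp(1).
\]
\begin{enumerate}
\item[(i)] $M^{12n-6}$ admits a metric with almost positive curvature for which the projection $M^{12n-6}\to\HP^{n-1}$ given by the first factor is a Riemannian submersion.
\item[(ii)] $M^{12n-6}$ has the cohomology ring of $\HP^{n-1}\times\sph^{4n-1}\times\sph^{4n-1}$, but is not homeomorphic to this product.
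\end{enumerate}
\end{main}

These manifolds are $3$--connected and even-dimensional, with Euler characteristic zero. Their odd rational homotopy has dimension three, whereas it has dimension at most two for all the almost positively curved manifolds that we know of in the literature.

The fibre in (i) has more than twice the dimension of the base. The Petersen--Wilhelm conjecture predicted that in positive curvature the fibre is smaller than the base. The counterexamples in \cite{CGS,LP} have fibre and base of equal dimension, and in the almost positively curved examples of \cite{Ke} the fibre is larger by at most three.

Our second application allows any number of factors. A metric has $\Ric_k>0$ if $\sum_{j=1}^k\sec(v,w_j)>0$ for all orthonormal $v,w_1,\dots,w_k$. Thus $\Ric_1>0$ is positive curvature, and the condition weakens as $k$ grows.

\begin{main}\label{B}
Any product of $N\ge2$ spheres, each of dimension $2$ or $3$, admits a non-negatively curved metric with $\Ric_N>0$. On the Lie group $(\sph^3)^N$ the metric can be chosen left-invariant, and no left-invariant metric on this group has $\Ric_{N-1}>0$.
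\end{main}

The product metric on $(\sph^3)^N$ has $\Ric_k>0$ only for $k\ge 3N-2$. The case $N=2$ of Theorem \ref{B} is known; see Mouill\'e \cite{Mo}, and \cite{DDGR} for further products of two spheres.

Both results come from the following construction. Let $G$ be a compact Lie group, and fix an $\Ad$--invariant inner product on its Lie algebra $\g$. Given distinct real numbers $a_1,\dots,a_N$, the \emph{Lax matrix} of $X=(X_1,\dots,X_N)\in\g^N$ is
\[
\ell_X(z)=\sum_{i=1}^N\frac{X_i}{z-a_i}.
\]
The \emph{momentum} of a tangent vector to $G^N$ is its metric dual, regarded as an element of $\g^N$ (see Section \ref{S1}).

\begin{main}\label{C}
For each $N\ge2$ there are distinct real numbers $a_1,\dots,a_N$ with the following property. For every compact Lie group $G$, the group $G^N$ carries a left-invariant metric of non-negative curvature, right-invariant under the diagonal $\Delta G$, in which the plane with momenta $X,Y$ has zero curvature if and only if
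\[
[\ell_X(z),\ell_Y(z)]=0\quad\text{for all }z.
\]
\end{main}

A non-zero vector has a non-zero Lax matrix, so the cancellation described above cannot occur. We call these \emph{Gaudin metrics}, since their kinetic energy is a combination of Casimir functions and the quadratic Hamiltonians of the Gaudin model \cite{Ga}. The Lax matrix, and the splitting of rational functions used in the proof, are standard in integrable systems \cite{RS}. To our knowledge, their consequences for curvature are new. Non-negatively curved left-invariant metrics near a bi-invariant one were studied by Huizenga and Tapp \cite{HT}. The use of iterated Cheeger deformations to remove planes of zero curvature goes back to Eschenburg \cite{Es} and Wilking \cite{Wi}.

We do not obtain any new manifold with positive sectional curvature. Moreover, the proof of Theorem \ref{A} does not extend to four or more spheres; see Remark \ref{four}.

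Section \ref{S1} collects the facts about left-invariant metrics which we need. Theorem \ref{C} is proved in Section \ref{S2} and Theorem \ref{B} in Section \ref{S3}. The two parts of Theorem \ref{A} occupy Sections \ref{S4} and \ref{S5}.

\section{Left-invariant metrics and their quotients}\label{S1}

Let $L$ be a compact Lie group and $\ip{\,}{\,}$ an $\Ad$--invariant inner product on $\mf l$. We identify all tangent spaces with $\mf l$ by left translation. For a positive definite, self-adjoint endomorphism $\Gamma$ of $\mf l$, write $\ip{X}{Y}_\Gamma=\ip{X}{\Gamma Y}$. We associate to $\Gamma$ the left-invariant metric $\ip{\,}{\,}_{\Gamma^{-1}}$. The momentum of a tangent vector $x$ is then $X=\Gamma^{-1}x$.

Let $\kappa(X,Y)$ be the unnormalised sectional curvature of $x=\Gamma X$ and $y=\Gamma Y$, and set
\[
T=[X,y]+[Y,x],\qquad U=[X,y]+[x,Y].
\]
The adjoint of $\mathrm{ad}_x$ for our metric sends $y$ to $-\Gamma[x,Y]$. Hence the usual formula for the curvature of a left-invariant metric \cite[Chapter 3]{CE} reads
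\begin{equation}\label{curv}
\kappa(X,Y)=\tfrac14|T|_\Gamma^2-\ip{[X,x]}{[Y,y]}_\Gamma+\tfrac12\ip{[x,y]}{U}-\tfrac34|[x,y]|^2_{\Gamma^{-1}} .
\end{equation}

In terms of momenta, a Cheeger deformation takes the following form.

\begin{lem}\label{cheeger}
Let $K$ be a compact Lie group with a bi-invariant metric, and let $\iota\colon K\to L$ be a homomorphism such that $\Gamma$ commutes with $\Ad_{\iota(K)}$. Then so does $\Gamma'=\Gamma+\iota\iota^*$, and
\[
\kappa'(X,Y)\ge\kappa(X,Y)+\tfrac14|[\iota^*X,\iota^*Y]|^2 .
\]
\end{lem}

\begin{proof}
The map $L\times K\to L$, $(g,k)\mapsto g\,\iota(k)^{-1}$, is a Riemannian submersion onto the metric associated to $\Gamma'$. The vector with momentum $X$ has horizontal lift with momentum $(X,-\iota^*X)$. Now apply O'Neill's formula.
\end{proof}

Suppose that a closed subgroup $H\subset L\times L$ acts freely and isometrically by $(h_1,h_2)\cdot g=h_1gh_2^{-1}$. A vector at $g$ with momentum $X$ is horizontal if and only if
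\begin{equation}\label{hor}
\ip{X}{\Ad_{g^{-1}}Z_1-Z_2}=0\quad\text{for all }(Z_1,Z_2)\in\mf h .
\end{equation}
This condition does not involve $\Gamma$. If $L$ has non-negative curvature, then so does the quotient, and every plane of zero curvature in the quotient lifts to a horizontal plane of zero curvature.

\section{Gaudin metrics}\label{S2}

Fix distinct real numbers $a_1,\dots,a_N$ and arbitrary real numbers $b_1,\dots,b_N$. Define a symmetric matrix $\Lambda=(\lambda_{ij})$ by
\[
\lambda_{ii}=1,\qquad \lambda_{ij}=\frac{b_i-b_j}{a_i-a_j}\quad(i\ne j),
\]
and assume that it is positive definite. On $\g^N$ put $(\Gamma X)_i=\sum_j\lambda_{ij}X_j$. This endomorphism commutes with $\Ad_{\Delta G}$, so the associated metric on $G^N$ is right-invariant under $\Delta G$.

The commutator of two Lax matrices has the partial fraction expansion
\begin{equation}\label{Omega}
\Omega=[\ell_X,\ell_Y]=\sum_i\Big(\frac{\sigma_i}{(z-a_i)^2}+\frac{\rho_i}{z-a_i}\Big),
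\end{equation}
where
\begin{equation}\label{sigmarho}
\sigma_i=[X_i,Y_i],\qquad \rho_i=\sum_{j\ne i}\frac{[X_i,Y_j]+[X_j,Y_i]}{a_i-a_j}.
\end{equation}
Notice that $\sum_i\rho_i=0$. The main point of the paper is that the curvature is a quadratic form in these coefficients alone.

\begin{prop}\label{formula}
Define $\theta\in\g^N$ by
\[
\theta_i=\sum_j\big((\lambda_{ij}^2-2\lambda_{ij})\sigma_j+(b_i-b_j)\lambda_{ij}\rho_j\big).
\]
Then
\begin{equation}\label{explicit}
\begin{split}
\kappa(X,Y)={}&\sum_{i,j}\lambda_{ij}(3-3\lambda_{ij}+\lambda_{ij}^2)\ip{\sigma_i}{\sigma_j}
+\sum_{i,j}(b_i-b_j)\lambda_{ij}(\lambda_{ij}-3)\ip{\sigma_i}{\rho_j}\\
&-\frac12\sum_{i,j}(b_i-b_j)^2\lambda_{ij}\ip{\rho_i}{\rho_j}-\frac34|\theta|^2_{\Gamma^{-1}} .
\end{split}
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal R$ be the Lie algebra of $\g$--valued rational functions of $z$ whose finite poles lie among the $a_i$. It is the direct sum of the subalgebra $\mathcal R_+$ of polynomials and the subalgebra $\mathcal R_-$ of functions vanishing at infinity. Write $\varphi=\varphi_++\varphi_-$ accordingly. The symmetric bilinear form
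\[
(\varphi,\psi)=\sum_i\Res_{z=a_i}\ip{\varphi}{\psi}
\]
vanishes on $\mathcal R_+\times\mathcal R_+$ and on $\mathcal R_-\times\mathcal R_-$.

Choose a real polynomial $f$ with $f(a_i)=b_i$ and $f'(a_i)=1$ for all $i$. Put $\phi_j(z)=(f(z)-b_j)/(z-a_j)$, so that $\phi_j(a_i)=\lambda_{ij}$ for all $i,j$. For $Z\in\g^N$ we have $(f\ell_Z)_+=\sum_j\phi_jZ_j$, and therefore
\begin{equation}\label{dict}
(\Gamma Z)_i=(f\ell_Z)_+(a_i),\qquad \ip{Z}{Z'}_\Gamma=(f\ell_Z,\ell_{Z'}).
\end{equation}
Furthermore, if $w\in\mathcal R_+$, the element of $\g^N$ with components $[Z_i,w(a_i)]$ has Lax matrix $[\ell_Z,w]_-$.

Abbreviate $\ell=\ell_X$ and $m=\ell_Y$, and put $\xi=(f\ell)_-$ and $\eta=(fm)_-$. By \eqref{dict}, the components of $x=\Gamma X$ and $y=\Gamma Y$ are the values at the $a_i$ of the polynomials
\[
x(z)=f\ell-\xi,\qquad y(z)=fm-\eta .
\]
Set
\[
V=[\ell,\eta]+[\xi,m],\qquad P=(f\Omega)_+,\qquad Q=(f\Omega)_-,\qquad u=\ell_U .
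\]
The vectors which occur in \eqref{curv} then have Lax matrices
\begin{equation}\label{lax}
\ell_{[X,x]}=-[\ell,\xi],\qquad \ell_{[Y,y]}=-[m,\eta],\qquad \ell_T=-[\ell,\eta]-[m,\xi],\qquad u=2Q-V .
\end{equation}

We begin with the first two terms of \eqref{curv}. The Jacobi identity gives
\[
\ip{[\ell,m]}{[\xi,\eta]}+\ip{[m,\xi]}{[\ell,\eta]}+\ip{[\xi,\ell]}{[m,\eta]}=0,
\]
and hence
\[
\tfrac14\big|[\ell,\eta]+[m,\xi]\big|^2-\ip{[\ell,\xi]}{[m,\eta]}=\tfrac14|V|^2-\ip{\Omega}{[\xi,\eta]} .
\]
Multiply by $f$ and take residues. Since $[\xi,\eta]\in\mathcal R_-$, we obtain
\begin{equation}\label{first}
\tfrac14|T|_\Gamma^2-\ip{[X,x]}{[Y,y]}_\Gamma=\tfrac14(fV,V)-(P,[\xi,\eta]).
\end{equation}

Next, using $V=2Q-u$,
\begin{equation}\label{xy}
[x(z),y(z)]=f^2\Omega-fV+[\xi,\eta]=f(P-Q)+fu+[\xi,\eta].
\end{equation}
Let $\Theta=(f(P-Q))_+$, and for the moment define $\theta$ by $\theta_i=\Theta(a_i)$. The $\mathcal R_+$--part of \eqref{xy} says that $[x,y]=\theta+\Gamma U$ in $\g^N$. Thus the last two terms of \eqref{curv} are
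\begin{equation}\label{last}
\begin{split}
\tfrac12\ip{[x,y]}{U}-\tfrac34|[x,y]|^2_{\Gamma^{-1}}
&=-\tfrac14|U|^2_\Gamma-\ip{\theta}{U}-\tfrac34|\theta|^2_{\Gamma^{-1}}\\
&=-\tfrac14(fu,u)-(f(P-Q),u)-\tfrac34|\theta|^2_{\Gamma^{-1}} .
\end{split}
\end{equation}
Pairing \eqref{xy} with the polynomial $P$ yields
\[
-(P,[\xi,\eta])=-(fP,Q)+(fP,u),
\]
while $V=2Q-u$ yields
\[
\tfrac14(fV,V)-\tfrac14(fu,u)=(fQ,Q)-(fQ,u).
\]
When \eqref{first} and \eqref{last} are added, all terms containing $u$ therefore cancel, and we are left with
\begin{equation}\label{closed}
\kappa(X,Y)=-(\Theta,Q)-\tfrac34|\theta|^2_{\Gamma^{-1}} .
\end{equation}

It remains to evaluate this expression. Write $\phi_j=1+(z-a_j)\chi_j$, where $\chi_j$ is a polynomial. From \eqref{Omega},
\[
P=\sum_j(\chi_j\sigma_j+\phi_j\rho_j),\qquad
Q=\sum_j\Big(\frac{b_j\sigma_j}{(z-a_j)^2}+\frac{\sigma_j+b_j\rho_j}{z-a_j}\Big),
\]
and consequently
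\[
\Theta=\sum_j\big((\phi_j^2-2\phi_j)\sigma_j+(f-b_j)\phi_j\rho_j\big).
\]
In particular, $\theta$ is the vector given in the statement. For $j\ne i$ we have $\phi_j'(a_i)=(1-\lambda_{ij})/(a_i-a_j)$, so
\[
\Theta'(a_i)=-\sum_{j\ne i}\frac{2(1-\lambda_{ij})^2}{a_i-a_j}\,\sigma_j+\sum_j(2\lambda_{ij}-\lambda_{ij}^2)\rho_j .
\]
Insert these values into
\[
(\Theta,Q)=\sum_i\big(b_i\ip{\sigma_i}{\Theta'(a_i)}+\ip{\sigma_i+b_i\rho_i}{\Theta(a_i)}\big)
\]
and symmetrise in $i$ and $j$. Then \eqref{closed} becomes \eqref{explicit}.
\end{proof}

We now choose the parameters so that the term in \eqref{explicit} involving only $\rho$ is positive.

\begin{lem}\label{points}
For every $N\ge2$ there are distinct $a_1,\dots,a_N\in\R$, and $b_1,\dots,b_N\in\R$, such that
\[
B(r)=-\sum_{i<j}k_{ij}r_ir_j,\qquad k_{ij}=\frac{(b_i-b_j)^3}{a_i-a_j},
\]
is positive definite on $\{r\in\R^N\mid\sum r_i=0\}$.
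\end{lem}

\begin{proof}
For $N=2$ take $a=b=(0,1)$. Given a solution for $N$, with form $B_N$, set
\[
a_{N+1}=a_N+\delta,\qquad b_{N+1}=b_N+c\delta .
\]
On the hyperplane $\sum r_i=0$ in $\R^{N+1}$ use the coordinates
\[
r'=(r_1,\dots,r_{N-1},r_N+r_{N+1}),\qquad w=\delta r_{N+1}.
\]
Since $k_{N,N+1}=c^3\delta^2$, the new form is
\[
B_N(r')+c^3w^2-c^3\delta\,w\,r'_N-w\sum_{j<N}\frac{k_{j,N+1}-k_{jN}}{\delta}\,r'_j .
\]
For fixed $c$ it converges, as $\delta\to0$, to
\[
B_N(r')+c^3w^2-w\sum_{j<N}d_jr'_j,\qquad
d_j=3c\,\frac{(b_N-b_j)^2}{a_N-a_j}-\frac{(b_N-b_j)^3}{(a_N-a_j)^2}.
\]
The $d_j$ are $O(c)$, so the limit is positive definite when $c$ is large. Fix such a $c$, and then take $\delta>0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $a$ and $b$ from Lemma \ref{points}, and use the parameters $a$ and $tb$ with $t>0$ small. Then $\Lambda=I+O(t)$ is positive definite, and $\theta=-\sigma+O(t|\sigma|+t^2|\rho|)$. By \eqref{explicit},
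\[
\kappa(X,Y)=\tfrac14|\sigma|^2-t^3\sum_{i<j}k_{ij}\ip{\rho_i}{\rho_j}+O\big(t|\sigma|^2+t^2|\sigma||\rho|+t^4|\rho|^2\big),
\]
where the implied constants depend only on $a$ and $b$. As $\sum\rho_i=0$, Lemma \ref{points} bounds the second term below by $2\varepsilon t^3|\rho|^2$ for some $\varepsilon>0$. Moreover
\[
2t^2|\sigma||\rho|\le t^{1/2}\big(|\sigma|^2+t^3|\rho|^2\big).
\]
Hence, for all small $t$,
\[
\kappa(X,Y)\ge\tfrac18|\sigma|^2+\varepsilon t^3|\rho|^2 .
\]
Together with \eqref{explicit}, this shows that $\kappa\ge0$, with equality exactly when $\sigma=\rho=0$, that is, when $[\ell_X,\ell_Y]=0$.
\end{proof}

\section{Intermediate Ricci curvature of products}\label{S3}

Theorem \ref{B} is a special case of an estimate for arbitrary homogeneous factors.

\begin{prop}\label{ric}
Let $H_1,\dots,H_N$ be closed subgroups of a compact Lie group $G$, and put
\[
k_i=\max_{0\ne Z\in\g}\ \dim\{W\in\mf h_i^\perp\mid[Z,W]=0\},\qquad k=k_1+\dots+k_N .
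\]
If $k$ is less than the dimension of $\prod_iH_i\backslash G$, then the metric induced on this manifold by the metric of Theorem \ref{C} is non-negatively curved and has $\Ric_k>0$.
\end{prop}

\begin{proof}
Let $X\ne0$ and $Y$ be horizontal momenta at $g=(g_1,\dots,g_N)$ with $\kappa(X,Y)=0$. By \eqref{hor}, $Y_i\in\Ad_{g_i^{-1}}\mf h_i^\perp$. The function $\ell_X$ is not identically zero, so its Laurent expansion at $a_i$ has a first non-zero coefficient $Z_i$. The term of lowest possible order in the expansion of $[\ell_X,\ell_Y]$ at $a_i$ has coefficient $[Z_i,Y_i]$, and this must vanish.

Thus $Y$ lies in a subspace of dimension at most $k$ which depends only on $X$ and $g$. Now let $v,w_1,\dots,w_k$ be orthonormal vectors in the quotient with $\sum_j\sec(v,w_j)=0$. Every summand vanishes. So the momenta of the horizontal lifts of all $k+1$ vectors lie in such a subspace, which is absurd.
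\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $G=\SU(2)$, and let each $H_i$ be trivial or a circle. Centralisers of non-zero elements of $\mf{su}(2)$ are one-dimensional, so $k_i=1$ and Proposition \ref{ric} applies.

For the last assertion we use Mouill\'e's extension of the theorems of Berger and Sugahara \cite{Mo}. It states that if a torus of rank $r\ge k+1$ acts isometrically on a closed manifold with $\Ric_k>0$, then a subtorus of codimension $k$ has a fixed point. The maximal torus of $(\sph^3)^N$ acts freely by left translations, so a left-invariant metric with $\Ric_k>0$ must have $k\ge N$.
\end{proof}

\section{Almost positive curvature on $M^{12n-6}$}\label{S4}

Regard $\HH^n$ as $\R^{4n}$ and let $G=\SO(4n)$. Scalar multiplication on the left embeds $\Sp(1)$ in $G$, with Lie algebra $\mf s=\Span\{I,J,K\}$. We identify $\mf{so}(4n)$ with $\Lambda^2\R^{4n}$. Let $\pi_j$ be the orthogonal projection onto the first $j$ quaternionic coordinates, with $\pi_0=0$. The subgroups
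\[
K_j=\SO(4j)\times\SO(4)^{n-j},\qquad j=1,\dots,n,
\]
satisfy $G=K_n\supset K_{n-1}\supset\dots\supset K_1\supset\Sp(1)$.

Begin with the metric of Theorem \ref{C} on $G^3$, and apply Lemma \ref{cheeger} to the diagonal embeddings of $K_n,K_{n-1},\dots,K_1$ in turn. The result is left-invariant, right-invariant under $\Delta\Sp(1)$, and non-negatively curved. It therefore induces a non-negatively curved metric on
\[
M^{12n-6}=\SO(4n-1)^3\backslash G^3/\Delta\Sp(1).
\]
Here $g\in G^3$ corresponds to $p=(p_1,p_2,p_3)\in(\sph^{4n-1})^3$, where $p_i=g_i^{-1}e$ and $e$ is a unit vector fixed by $\SO(4n-1)$.

Write $\bar X=X_1+X_2+X_3$. By \eqref{hor}, a momentum $X$ is horizontal if and only if
\begin{equation}\label{H}
X_i\in p_i\wedge\R^{4n}\quad(i=1,2,3)\qquad\text{and}\qquad\bar X\perp\mf s .
\end{equation}
By Theorem \ref{C} and Lemma \ref{cheeger}, the momenta $X,Y$ of a plane of zero curvature satisfy
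\begin{gather}
[\ell_X,\ell_Y]=0,\label{Z1}\\
[\pi_j\bar X\pi_j,\pi_j\bar Y\pi_j]=0\qquad(j=1,\dots,n).\label{Z2}
\end{gather}

We shall repeatedly use a simple observation. If $A\in\mf{so}(4n)$ has rank two and $C\in\mf{so}(4n)$ commutes with $A$, then $C$ preserves the image of $A$, and is either zero or invertible on it. In particular,
\begin{equation}\label{planes}
\text{commuting elements of rank two have equal or orthogonal images.}
\end{equation}

Put $W=\Span\{p_1,p_2,p_3\}$. We call $p$ \emph{generic} if
\begin{enumerate}
\item[(a)] $\ip{p_i}{p_j}\ne0$ for all $i,j$;
\item[(b)] $\pi_1p_1,\pi_1p_2,\pi_1p_3$ are linearly independent over $\R$;
\item[(c)] no non-zero element of $\Lambda^2W$ is orthogonal to $\mf s$.
\end{enumerate}
Given (b), condition (c) says that the $3\times3$ matrix with rows $(\ip{Ip_i}{p_j},\ip{Jp_i}{p_j},\ip{Kp_i}{p_j})$, $i<j$, is invertible. It holds for $p=(1,\mathrm i,\mathrm j)\in\HH^3\subset(\HH^n)^3$. Thus the non-generic points form a proper algebraic subset of $(\sph^{4n-1})^3$.

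\begin{lem}\label{class}
Suppose that there is a horizontal plane of zero curvature at a generic point $p$. Then there are orthogonal $2$--planes $F,F'\subset\R^{4n}$ such that:
\begin{enumerate}
\item[(i)] $W\subset F\oplus F'$;
\item[(ii)] $\Lambda^2F$ and $\Lambda^2F'$ are orthogonal to $\mf s$;
\item[(iii)] whenever $\pi_jF$ and $\pi_jF'$ are both $2$--dimensional, they are orthogonal.
\end{enumerate}
Moreover, each pair $(F,F')$ arises in this way from a set of points $p$ of dimension at most $6$.
\end{lem}

\begin{proof}
Let $X,Y$ be the momenta of a basis of the plane. By \eqref{Z1} and \eqref{sigmarho}, $[X_i,Y_i]=0$. The image of a non-zero element of $p_i\wedge\R^{4n}$ contains $p_i$, so \eqref{planes} shows that $X_i$ and $Y_i$ are linearly dependent. Write
\[
X_i=x_iA_i,\qquad Y_i=y_iA_i,
\]
where either $A_i\ne0$ and $(x_i,y_i)\ne(0,0)$, or all three vanish. If $A_i\ne0$, its image $E_i$ is a $2$--plane containing $p_i$. By (a), no two of the $E_i$ are orthogonal.

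With $\omega_{ij}=x_iy_j-x_jy_i$, the equations $\rho_i=0$ become
\begin{equation}\label{three}
\frac{\omega_{12}[A_1,A_2]}{a_1-a_2}=\frac{\omega_{23}[A_2,A_3]}{a_2-a_3}=\frac{\omega_{31}[A_3,A_1]}{a_3-a_1}.
\end{equation}
As $X$ and $Y$ are independent, not all of $\omega_{12},\omega_{23},\omega_{31}$ vanish.

Suppose that one of them does. Then $[A_i,A_j]=0$ whenever $\omega_{ij}\ne0$, and in that case $E_i=E_j=\Span\{p_i,p_j\}$. Fix such a pair $i,j$, and let $k$ be the third index. If $A_k\ne0$, then $\omega_{ki}$ or $\omega_{kj}$ is non-zero, so $p_k\in\Span\{p_i,p_j\}$, contrary to (b). If $A_k=0$, then the plane contains a momentum whose only non-zero component is $A_i$. By \eqref{H} we get $p_i\wedge p_j\perp\mf s$, contrary to (c).

Hence all $\omega_{ij}$, $i\ne j$, are non-zero. After rescaling the $A_i$ and changing basis, we may assume that
\[
X=(A_1,A_2,A_3),\qquad Y=(a_1A_1,a_2A_2,a_3A_3).
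\]
Then \eqref{three} reads $[A_1,A_2]=[A_2,A_3]=[A_3,A_1]$. Equivalently, $C=\bar X=A_1+A_2+A_3$ commutes with every $A_i$.

Suppose that $C=0$. Cartan's lemma gives $A_i=\sum_{j\ne i}c_{ij}\,p_i\wedge p_j$ with $c_{ij}=c_{ji}$ not all zero. Then
\[
\bar Y=\sum_{i<j}(a_i-a_j)c_{ij}\,p_i\wedge p_j
\]
is a non-zero element of $\Lambda^2W$ orthogonal to $\mf s$, contrary to (c). So $C\ne0$.

Each $E_i$ is invariant under $C$, and so lies in an eigenspace of the symmetric endomorphism $C^2$. By (a) it is the same eigenspace for all $i$. The image of $C$ lies in $E=E_1+E_2+E_3$, so the eigenvalue is not zero. Thus $C=\mu\mathcal J$ on $E$, where $\mu\ne0$ and $\mathcal J$ is an orthogonal complex structure on $E$. The $E_i$ are complex lines, and $A_i=c_i\mathcal JP_i$, where $c_i\ne0$ and $P_i$ is the orthogonal projection onto $E_i$. We have
\begin{equation}\label{proj}
c_1P_1+c_2P_2+c_3P_3=\mu\,\mathrm{id}_E .
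\end{equation}
Since $W\subset E$, the complex dimension of $E$ is $2$ or $3$. If it were $3$, the sum $E_1+E_2+E_3$ would be direct, and applying \eqref{proj} to $E_1$ would give $E_1\perp E_2$. So it is $2$.

Write $P_i=\frac12(\mathrm{id}_E+\nu_i)$, where $\nu_i$ is a unit vector in the Euclidean $3$--space of traceless Hermitian operators on $E$. Then $\sum c_i\nu_i=0$. No two of the $\nu_i$ are opposite, since the $E_i$ are not orthogonal. No two are equal, since the relation would then force all three to be equal. Hence the $\nu_i$ span a plane $\Pi$, and the relation among them is unique up to scale. It follows that
\[
\nu=\sum_i a_ic_i\nu_i\ne0 .
\]
Let $F$ and $F'$ be the eigenlines of $\nu$. As $\bar Y=\frac12\mathcal J\big((\sum a_ic_i)\mathrm{id}_E+\nu\big)$, we find
\[
\Span\{\bar X,\bar Y\}=\Lambda^2F\oplus\Lambda^2F' .
\]
Now (i) is clear and (ii) follows from \eqref{H}. By (i) and (b), $\pi_jF\ne\pi_jF'$ for $j\ge1$, so (iii) follows from \eqref{Z2} and \eqref{planes}.

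Finally, fix $(F,F')$. This determines $E$, and up to finitely many choices it determines $\mathcal J$ and the line $\R\nu$. The plane $\Pi\supset\R\nu$ depends on one parameter. The angles between the $\nu_i$ in $\Pi$ depend on two more, and they determine $(c_1,c_2,c_3)$ up to scale. Rotating the $\nu_i$ simultaneously in $\Pi$ rotates $\nu$ through the same angle. So the position of the triple in $\Pi$, and with it the $E_i$, is now determined up to finitely many choices. Choosing unit vectors $p_i\in E_i$ adds three parameters, which makes six.
\end{proof}

\begin{lem}\label{count}
The pairs $(F,F')$ which arise in Lemma \ref{class} lie in a semi-algebraic set of dimension at most $12n-10$.
\end{lem}

\begin{proof}
By (i) and (b), $\pi_1F+\pi_1F'$ has dimension at least $3$. Interchanging $F$ and $F'$ if necessary, we may assume that $\pi_jF'$ is $2$--dimensional for all $j\ge1$. Let $s\in\{0,\dots,n-1\}$ be the largest index with $\dim\pi_sF\le1$. For $j>s+1$ let $F_j=(\pi_j-\pi_{j-1})F$ and $r_j=\dim F_j\in\{0,1,2\}$. There are finitely many possibilities for $s$ and the $r_j$, and we fix one of them.

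A basis $u,u'$ of $F$ is a real $4n\times2$ matrix, which we divide into $n$ blocks $(u_j,u'_j)\in\HH^2$. The first $s$ blocks together have rank at most one, a condition of codimension at least $4s-1$. For $j>s+1$ the $j$th block has rank $r_j$, a condition of codimension $(4-r_j)(2-r_j)$. Condition (ii) for $F$ reads
\[
\sum_{j=1}^n\operatorname{Im}(u'_j\bar u_j)=0 .
\]
The block $(u_{s+1},u'_{s+1})$ is non-zero and is not involved in the rank conditions above. The map $(v,v')\mapsto\operatorname{Im}(v'\bar v)$ is a submersion from $\HH^2\setminus\{0\}$ to $\operatorname{Im}\HH$. Therefore (ii) has codimension $3$ in addition to them. Subtracting $4$ for the choice of basis, we see that $F$ depends on at most
\[
8n-(4s-1)-\sum_{j>s+1}(4-r_j)(2-r_j)-7
\]
parameters.

By (iii), $F'$ is orthogonal to $\pi_jF$ for every $j>s$. Hence it is orthogonal to
\[
\pi_{s+1}F\oplus\bigoplus_{j>s+1}F_j,
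\]
which has dimension $2+\sum r_j$. So, given $F$, the plane $F'$ depends on at most $8n-8-2\sum r_j$ parameters.

Since $(4-r)(2-r)+2r\ge4$ for $r=0,1,2$, the total is at most
\[
16n-4s-14-4(n-s-1)=12n-10 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(i)]
By Lemmas \ref{class} and \ref{count}, the generic points which carry a horizontal plane of zero curvature lie in a semi-algebraic set of dimension at most $12n-4$. As $(\sph^{4n-1})^3$ has dimension $12n-3$, the points carrying such a plane form a nowhere dense set. Hence $M^{12n-6}$ has almost positive curvature.

A covector pulled back from $\HP^{n-1}$ corresponds to a momentum $(X_1,0,0)$. Its squared length is $|X_1|^2+\sum_j|(X_1)_{\mf k_j}|^2$, which does not depend on $p_2$ or $p_3$. So the projection is a Riemannian submersion for the metric on $\HP^{n-1}$ defined by this expression.
\end{proof}

\begin{rmk}
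With two spheres the argument is much shorter, and one classical Cheeger deformation suffices. If $p_1,p_2$ are independent and not orthogonal, then \eqref{planes} leaves only the plane with momenta $(p_1\wedge p_2,0)$ and $(0,p_1\wedge p_2)$. This is horizontal for the diagonal Hopf action of $\sph^1$ only when $\ip{Ip_1}{p_2}=0$. Thus $(\sph^{2n-1}\times\sph^{2n-1})/\sph^1$ and $(\sph^{4n-1}\times\sph^{4n-1})/\Sp(1)$ admit almost positive curvature for all $n\ge2$.
\end{rmk}

\begin{rmk}\label{four}
For $N$ spheres, take symmetric coefficients $c_{ij}$, and put $X_i=\sum_jc_{ij}\,p_i\wedge p_j$ and $Y_i=a_iX_i$. Then $\bar X=0$ and $\ell_Y=z\ell_X$, so \eqref{Z1} and \eqref{Z2} hold. Horizontality imposes only three linear conditions on the $\binom N2$ coefficients. For $N\ge4$ they have a non-trivial solution at every point, and our argument fails.
\end{rmk}

\section{Topology of $M^{12n-6}$}\label{S5}

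Let $\mathcal H$ be the real $4$--plane bundle over $\HP^{n-1}$ associated to the Hopf fibration and the standard representation of $\Sp(1)$. Let $\mathcal A$ be the $3$--plane bundle associated to the adjoint representation. We use the same letters for their pull-backs.

\begin{proof}[Proof of Theorem \ref{A}(ii)]
The manifold $M=M^{12n-6}$ is the fibre product of two copies of the sphere bundle $S(n\mathcal H)\to\HP^{n-1}$. The Euler class of this bundle lies in $H^{4n}(\HP^{n-1};\mathbb Z)=0$. So there is a class in $H^{4n-1}(S(n\mathcal H);\mathbb Z)$ which restricts to a generator on the fibre. Its square vanishes, because $S(n\mathcal H)$ has dimension $8n-5$. Let $x$ and $y$ be its two pull-backs to $M$. The Leray--Hirsch theorem gives
\[
H^*(M;\mathbb Z)=\mathbb Z[u]/(u^n)\otimes\Lambda(x,y),\qquad \deg u=4,
\]
which is the cohomology ring of $\HP^{n-1}\times\sph^{4n-1}\times\sph^{4n-1}$.

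The tangent bundle of $\sph^{4n-1}$ plus a trivial line is equivariantly isomorphic to $\sph^{4n-1}\times\HH^n$. Consequently
\[
TM\oplus\mathcal A\oplus\R^3\cong3n\mathcal H,\qquad T\HP^{n-1}\oplus\mathcal A\oplus\R\cong n\mathcal H .
\]
Restricting the two representations to a maximal torus shows that $p_1(\mathcal H)=2u$ and $p_1(\mathcal A)=4u$, for a suitable sign of $u$. Hence
\[
p_1(M)=(6n-4)u,\qquad p_1(\HP^{n-1}\times\sph^{4n-1}\times\sph^{4n-1})=(2n-4)u .
\]
In both cases $u$ generates $H^4\cong\mathbb Z$, and $6n-4>|2n-4|$ for $n\ge2$. By Novikov's theorem that rational Pontrjagin classes are topological invariants, the two manifolds are not homeomorphic.
\end{proof}

\end{document}
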